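\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Jb}{\overline{\mathcal{J}}}
\title{Isogenies of hyper-K\"ahler manifolds and twists of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Twisting a Lagrangian fibration changes a hyper-K\"ahler manifold into an isogenous one. We prove that this operation accounts for all rational Hodge isometries between deformation equivalent projective hyper-K\"ahler manifolds with $b_2\geq5$ and an isotropic divisor class. Every such isometry is thus induced by a common generically finite cover on which the two symplectic forms coincide. We deduce the same conclusion for all projective $K3$ surfaces. We also realize the isogenies of cubic fourfolds by dominant rational maps between O'Grady tenfolds.
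\end{abstract}

\section{Introduction}

Let $X$ be a projective hyper-K\"ahler manifold of dimension $2n$, with symplectic form $\sigma$. The Torelli theorem recovers $X$, up to birational equivalence, from the position of $\sigma$ in the marked lattice $H^2(X,\Z)$. A coarser invariant is the position of $\sigma$ in the rational transcendental space
$$T(X)={\rm NS}(X)^\perp\subset H^2(X,\Q),$$
equipped with the Beauville--Bogomolov form $(\,,\,)$. For $K3$ surfaces, Shafarevich \cite{Sh} asked for the geometric meaning of this invariant. The model is the case of abelian varieties, where the rational Hodge structure determines the variety up to a common finite cover.

Lagrangian fibrations provide examples with this behaviour. Let $Y$ be a general cubic fourfold. Laza, Sacc\`a and Voisin \cite{LSV} compactified the family of intermediate Jacobians of its hyperplane sections to a hyper-K\"ahler manifold $\Jb(Y)$ of OG10 type. Voisin \cite{VoTw} did the same for the torsor of $1$-cycles of degree $1$, and noted that the resulting manifold $\Jb^T(Y)$ rationally dominates $\Jb(Y)$. For very general $Y$ the two are not birational \cite{Sa}.

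In general, we call $X'$ a \emph{twist} of $X$ if both are birational to projective hyper-K\"ahler manifolds with Lagrangian fibrations over $\PP^n$ whose generic fibers are torsors under the same abelian variety over $\C(\PP^n)$. The form $\sigma$ then determines a symplectic form $\sigma'$ on $X'$ (see Section \ref{secalb}), and we call $(X',\sigma')$ a twist of $(X,\sigma)$.

A twist may carry a second Lagrangian fibration, which can be twisted in turn. Our main result is a Torelli theorem over $\Q$, which says that this process reaches every manifold that Hodge theory allows.

\begin{theo}\label{main}
Let $(X,\sigma)$ and $(X',\sigma')$ be deformation equivalent projective hyper-K\"ahler manifolds with $b_2\geq5$. Assume that ${\rm NS}(X)$ contains a nonzero isotropic class. The following are equivalent.

(1) There is an isometry $\phi:T(X)\to T(X')$ with $\phi(\sigma)=\sigma'$.

(2) One can pass from $(X,\sigma)$ to $(X',\sigma')$ by at most $3b_2$ successive twists, within the deformation class of $X$.

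(3) There are a smooth connected projective variety $Z$ and surjective generically finite morphisms $p:Z\to X$ and $q:Z\to X'$, of the same degree, such that $p^*\sigma=q^*\sigma'$.

In this case $p^*=q^*\circ\phi$ on $T(X)$, so that $\phi=q_*p^*/\deg q$.
\end{theo}

By Meyer's theorem, the hypothesis on ${\rm NS}(X)$ holds whenever the Picard number is at least $5$. A $K3$ surface need not have an isotropic divisor class, but one of its Hilbert schemes always does. This allows us to remove the hypothesis in dimension $2$.

\begin{theo}\label{k3}
Conditions (1) and (3) are equivalent for any two projective $K3$ surfaces $(S,\sigma)$ and $(S',\sigma')$, of arbitrary Picard number.
\end{theo}

For cubic fourfolds, all the varieties in the chain can be taken to be O'Grady tenfolds. Write $L(Y)$ for $H^4(Y,\Z)_{prim}$ with the sign of the form changed, viewed as a Hodge structure of weight $2$. Write $T(Y)$ for its rational transcendental part.

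\begin{theo}\label{cubic}
(1) Let $Y$ and $Y'$ be smooth cubic fourfolds. Then $T(Y)$ and $T(Y')$ are Hodge isometric if and only if there is a diagram of dominant rational maps between projective manifolds of OG10 type
$$\Jb^T(Y)=M_0\dashrightarrow J_1\dashleftarrow M_1\dashrightarrow\cdots\dashrightarrow J_k\dashleftarrow M_k=\Jb^T(Y'),\qquad k\leq72,$$
in which $J_i$ has a Lagrangian fibration with a rational section, and $M_{i-1}$ and $M_i$ are twists of $J_i$ with respect to this fibration.

(2) Let $Y$ be very general and let $r\geq5$ be a prime. Let $w\in L(Y)\setminus rL(Y)$ satisfy $(w,w)\in2r^2\Z$. Then the Kneser neighbor
$$L'=\{y\in L(Y):(y,w)\in r\Z\}+\Z\,\frac wr$$
is Hodge isometric to $L(Y')$ for a smooth cubic fourfold $Y'$. Moreover, there is a manifold of OG10 type with two Lagrangian fibrations whose generic fibers are torsors under the intermediate Jacobian fibrations of $Y$ and of $Y'$ respectively.
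\end{theo}

Let us compare with earlier work. Rational Hodge isometries of $K3$ surfaces are known to be induced by algebraic cycles with rational coefficients. This is due to Mukai \cite{Mu} for large Picard number, to Nikulin \cite{Ni} in the presence of an isotropic divisor class, and to Buskin \cite{Bu} in general, with a second proof by Huybrechts \cite{Hu2}. Markman \cite{Ma3} proved it for manifolds of $K3^{[n]}$ type. In these works the cycles are built from Chern classes of sheaves.

What we add is that the cycle can be taken irreducible and Lagrangian, and that it comes from fiberwise isogenies. It is a $K$-isocorrespondence in the sense of Voisin \cite{VoK}. The argument is the same for all deformation types and uses no hyperholomorphic bundles. For a $K3$ surface and a two-dimensional moduli space of sheaves on it, a cover as in (3) can also be extracted from results of O'Grady and Voisin on second Chern classes \cite{OG}, \cite{VoOG}. The twisted version \cite{CLZ} of those results should give another route to Theorem \ref{k3}.

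The description of twists by lines in the period domain is due to Markman \cite{Ma2}, Verbitsky \cite{Ve2} and Abasheva--Rogov \cite{AR}. The cohomology of a single twist is studied in \cite{Bai}, and the twists of $\Jb(Y)$ in \cite{DMS}. Hartlieb and Shah \cite{HS} use twists with two transverse fibrations to construct derived equivalences. The idea of factoring an isometry into reflections is taken from \cite{Bu}, \cite{Hu2}.

The method has two limits. In dimension at least $4$, Theorem \ref{main} says nothing when ${\rm NS}(X)$ is anisotropic, in particular in Picard number $1$. We also obtain nothing on Hodge similarities that are not rational multiples of isometries.

Section \ref{sec1} collects the facts we need. Theorems \ref{main}, \ref{k3} and \ref{cubic} are proved in Sections \ref{sec2}, \ref{sec3} and \ref{sec4} respectively.

\section{Periods and Lagrangian fibrations}\label{sec1}

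\subsection{The period map and isotropic classes}

Fix a deformation type with $b_2\geq5$, its lattice $\Lambda$, and a connected component $\mathfrak M$ of the moduli space of marked manifolds. A \emph{period} is a vector $\omega\in\Lambda_\C$ with $(\omega,\omega)=0$ and $(\omega,\overline\omega)>0$. We do not identify proportional vectors. We call $\omega$ \emph{projective} if $\omega^\perp\cap\Lambda_\Q$ contains a vector of positive square. This holds in particular if it contains two isotropic vectors with nonzero product.

We use the following known results.

\smallskip
(P1) Every period $\omega$ is the class of a symplectic form on some marked manifold in $\mathfrak M$. This manifold is projective if and only if $\omega$ is projective \cite{Hu1}.

\smallskip
(P2) Two projective manifolds in $\mathfrak M$ with the same period are birational \cite{Ve1}. The birational map can be chosen compatible with the markings up to reflections in divisor classes \cite[Theorem 1.6]{Ma1}, and it then preserves the symplectic forms. A projective period therefore determines a pair $(X,\sigma)$ up to birational equivalence, which we denote by $X(\omega)$.

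\smallskip
(P3) The hyperplanes orthogonal to the MBM classes of type $(1,1)$ cut the positive cone into chambers. These chambers are the K\"ahler cones of the manifolds in $\mathfrak M$ with the given period \cite{AV1}, \cite[Section 5]{Ma1}. The primitive MBM classes have bounded negative square \cite{AV2}.

\smallskip
(P4) A nef line bundle with nonzero isotropic first Chern class is semiample \cite{EM}, \cite{OA1}. On a projective manifold it defines a Lagrangian fibration \cite{Mat1}, whose base is $\PP^n$ \cite{OA2}, \cite{Kim}. For the known deformation types these statements are older (see \cite[Section 3]{BMS}), and only those cases are needed for Theorems \ref{k3} and \ref{cubic}.

\smallskip
(P5) Let $\pi:X\to\PP^n$ be a Lagrangian fibration and let $\eta$ be the Fubini--Study form, of class $c_1(\mathcal O(1))$. For each $t\in\C$, the form $\sigma_t=\sigma+t\pi^*\eta$ is holomorphic symplectic for a unique complex structure $X_t$ on the underlying manifold. These structures form a holomorphic family, and the same map $\pi$ is a holomorphic Lagrangian fibration on each $X_t$ \cite{Ve2}, \cite{BDV}. Every $X_t$ is K\"ahler \cite{SV}.

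\begin{lemm}\label{nef}
Let $\omega$ be a projective period and let $e\in\Lambda_\Q$ be a nonzero isotropic vector orthogonal to $\omega$. Then some manifold in $\mathfrak M$ with period $\omega$ has a Lagrangian fibration $\pi$ over $\PP^n$ with $c_1(\pi^*\mathcal O(1))\in\Q e$.
\end{lemm}

\begin{proof}
Choose a manifold in $\mathfrak M$ with period $\omega$ and a K\"ahler class $h$ on it. By the Hodge index theorem $(h,e)\neq0$, so we can rescale $e$ to be integral with $(h,e)>0$. The classes $h_s=h+se$, for $s\geq0$, lie in the positive cone.

Suppose that a primitive MBM class $z$ of type $(1,1)$ is orthogonal to $h_s$. Since $(z,h)\neq0$, we have $(z,e)\neq0$. Apply the Cauchy--Schwarz inequality to $z$ and the projection of $e$ in the negative definite space $h_s^\perp\subset H^{1,1}_{\mathbb R}$. It gives
$$1\leq(z,e)^2\leq\frac{-(z,z)\,(h,e)^2}{(h,h)+2s(h,e)}.$$
By (P3), this bounds $s$ independently of $z$. Hence $h_s$ stays in a single chamber for $s\gg0$, and $e=\lim h_s/s$ is nef on the corresponding manifold. We conclude by (P4).
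\end{proof}

\subsection{The Albanese fibration and common covers}\label{secalb}

Let $\pi:X\to\PP^n$ be a Lagrangian fibration with $X$ projective, and let $U\subset\PP^n$ be a dense Zariski open set over which $\pi$ is smooth. Then $X_U$ is a torsor under an abelian scheme $\pi_A:A\to U$, the \emph{Albanese fibration}. We recall its symplectic structure (see \cite{DM}).

A covector $\xi\in T_b^*U$ defines a vector field $v_\xi$ on the fiber $X_b$ by
\begin{equation}\label{ham}
\iota_{v_\xi}\sigma=\pi^*\xi.
\end{equation}
The time one flows of these fields give a transitive action of $T_b^*U$ on $X_b$. Analytically we thus have $A=T^*U/\Gamma$, where $\Gamma$ is the family of stabilizers.

By Cartan's formula, translation by a local holomorphic $1$-form $\alpha$ pulls $\sigma$ back to $\sigma+\pi^*d\alpha$. The local sections of $\Gamma$ are therefore closed. It follows that the differential of the tautological $1$-form of $T^*U$ descends to a symplectic form $\sigma_A$ on $A$. This form is additive: its pull-back by the sum map $A\times_UA\to A$ is $pr_1^*\sigma_A+pr_2^*\sigma_A$.

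For a local section $s$ of $\pi$, the isomorphism $i_s:a\mapsto s+a$ satisfies
\begin{equation}\label{sec}
i_s^*\sigma=\sigma_A+\pi_A^*s^*\sigma.
\end{equation}
Indeed, the two sides have the same contraction with vertical vectors by (\ref{ham}), and both restrict to $d\alpha+s^*\sigma$ on the section defined by $\alpha$.

\begin{lemm}\label{mu}
After shrinking $U$, for every sufficiently divisible $d>0$ there is a finite \'etale $U$-morphism $\mu:X_U\to A$, of degree $d^{2n}$, such that
$$\mu(x+a)=\mu(x)+da,\qquad\mu^*\sigma_A=d\cdot\sigma.$$
\end{lemm}

\begin{proof}
Choose an irreducible subvariety $D\subset X$ which is generically finite of degree $d$ onto $\PP^n$. Shrink $U$ so that $D_U\to U$ is finite \'etale, and set
$$\mu(x)=\sum_{y\in D\cap X_{\pi(x)}}(x-y).$$
The first formula is clear, and it shows that $\mu$ is finite \'etale of degree $d^{2n}$.

Locally $D$ is a union of sections $s_1,\dots,s_d$. By (\ref{sec}) and additivity,
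$$\mu^*\sigma_A=d\cdot\sigma-\pi^*\sum_is_i^*\sigma.$$
The form $\sum_is_i^*\sigma$ is the trace of a holomorphic $2$-form on a desingularization of $D$. It therefore extends holomorphically to $\PP^n$, and so it vanishes. To replace $d$ by $kd$, replace $\mu$ by $k\mu$.
\end{proof}

The lemma shows that $\sigma_A$ is a multiple of the trace of $\sigma$ under $\mu$. Hence it extends to any smooth projective model $\overline A$ of $A$. It spans $H^{2,0}(\overline A)$, because $\mu^*$ is injective on forms.

Now let $X'$ be a twist of $X$. We have an isomorphism $A\cong A'$ of Albanese fibrations over some $U$. By the above, there is a unique symplectic form $\sigma'$ on $X'$ for which $\sigma_{A'}=\sigma_A$. This is the normalization meant in the introduction.

A \emph{common cover} of $(X,\sigma)$ and $(X',\sigma')$ is a triple $(Z,p,q)$ as in Theorem \ref{main}(3), without the condition on degrees. Having a common cover depends only on the birational classes of the two pairs. It is also a transitive relation: one desingularizes a dominant component of the fiber product.

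\begin{lemm}\label{twistcover}
If $(X',\sigma')$ is a twist of $(X,\sigma)$, they have a common cover with $\deg p=\deg q$.
\end{lemm}

\begin{proof}
Choose $\mu$ and $\mu'$ as in Lemma \ref{mu}, with the same $U$ and $d$. Let $Z$ be a smooth projective model of a component of $X_U\times_AX'_U$, chosen so that it maps to $X$ and $X'$. We have $\mu p=\mu'q$. Pulling back $\sigma_A$ gives $p^*\sigma=q^*\sigma'$, and taking degrees gives $\deg p=\deg q$.
\end{proof}

By the Lefschetz theorem on $(1,1)$-classes, $T(X)$ is the smallest subspace of $H^2(X,\Q)$ whose complexification contains $\sigma$. A $\Q$-linear map defined on $T(X)$ is therefore determined by its value on $\sigma$.

\begin{lemm}\label{coveriso}
Let $X$ and $X'$ be deformation equivalent, and let $(Z,p,q)$ be a common cover of $(X,\sigma)$ and $(X',\sigma')$. Then $\phi=q_*p^*/\deg q$ maps $T(X)$ onto $T(X')$, sends $\sigma$ to $\sigma'$, and satisfies $p^*=q^*\phi$ on $T(X)$. It is an isometry on $T(X)$ if and only if $\deg p=\deg q$.
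\end{lemm}

\begin{proof}
We have $\phi(\sigma)=\sigma'$ by the projection formula. The minimality of $T(X)$ and $T(X')$ then gives $\phi(T(X))=T(X')$ and $p^*=q^*\phi$.

By Fujiki's relation, $\int_X(\sigma\overline\sigma)^n=c\,(\sigma,\overline\sigma)^n$, where $c>0$ depends only on the deformation type. Integrating over $Z$, we get
$$\deg p\cdot(\sigma,\overline\sigma)^n=\deg q\cdot(\sigma',\overline{\sigma'})^n.$$
So the degrees agree if and only if $(\sigma,\overline\sigma)=(\sigma',\overline{\sigma'})$. This holds if $\phi$ is an isometry.

Conversely, assume that it holds, and let $\phi^\dagger:T(X')\to T(X)$ be the adjoint of $\phi$. It is a morphism of Hodge structures, so $\phi^\dagger\phi(\sigma)=\lambda\sigma$ for some $\lambda\in\C$. Pairing with $\overline\sigma$ gives $\lambda=1$. Hence $\phi^\dagger\phi$ is the identity of $T(X)$.
\end{proof}

\section{Chains of twists}\label{sec2}

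We first express twisting in terms of periods.

\begin{prop}\label{move}
Let $\omega$ be a projective period and let $e\in\Lambda_\Q$ be a nonzero isotropic vector orthogonal to $\omega$. Let $t\in\C$ be such that the period $\omega+te$ is also projective. Then $X(\omega+te)$ is a twist of $X(\omega)$.
\end{prop}

\begin{proof}
Take $\pi:X\to\PP^n$ as in Lemma \ref{nef}. After rescaling $e$ and $t$, we may assume that $e=[\pi^*\eta]$. By (P5), the manifold $X_t$, with the marking of $X$, belongs to $\mathfrak M$, and $\sigma_t$ has class $\omega+te$. By (P1) it is projective, so $(X_t,\sigma_t)$ represents $X(\omega+te)$.

The map $\pi$ has the same set $U$ of regular values on $X$ and on $X_t$. A vertical vector has zero contraction with $\pi^*\eta$. Hence (\ref{ham}) defines the same real vector fields for $\sigma$ and for $\sigma_t$, and the two actions of $T^*U$ have the same stabilizers $\Gamma$. Both Albanese fibrations are thus analytically equal to $T^*U/\Gamma$, with the same symplectic form.

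Finally, an isomorphism between the integral variations of Hodge structure of two abelian schemes over $U$ comes from an algebraic isomorphism \cite[4.4.3]{De}.
\end{proof}

We call the passage from $\omega$ to $\omega+te$ in Proposition \ref{move} a \emph{move along $e$}. The next lemma is the classical expression of a reflection through three Eichler transvections, read on periods.

\begin{lemm}\label{refl}
Let $e,f\in\Lambda_\Q$ be isotropic with $(e,f)=1$, and put $W=\langle e,f\rangle^\perp$. Let $w\in W$ satisfy $(w,w)\neq0$, and let $s_w$ be the reflection in $w$. Then any period $\omega\in W_\C$ is carried to $s_w\omega$ by three moves.
\end{lemm}

\begin{proof}
Set $c=2/(w,w)$, $a=(\omega,w)$ and $g=f+w-c^{-1}e$. Then
$$(g,g)=0,\qquad(e,g)=1,\qquad(f,g)=-c^{-1}.$$
Define
\begin{align*}
\omega_1&=\omega-ae,\\
\omega_2&=\omega_1-ca\,g=s_w\omega-ca\,f,\\
\omega_3&=\omega_2+ca\,f=s_w\omega.
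\end{align*}
The vectors $\omega$ and $\omega_3$ are orthogonal to $e$ and $f$. The vector $\omega_1$ is orthogonal to $e$, and also to $g$ because $(\omega_1,g)=a-a$. The two expressions for $\omega_2$ show that it is orthogonal to $g$ and $f$.

Each of the four periods is thus orthogonal to a rational hyperbolic plane, hence projective. The three steps are moves along $e$, $g$ and $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{coveriso} gives (3)$\Rightarrow$(1) and the last assertion.

Assume (2). By Lemmas \ref{twistcover} and \ref{coveriso}, each twist induces an isometry of transcendental spaces which matches the symplectic forms. Composing these isometries gives (1). By transitivity, $(X,\sigma)$ and $(X',\sigma')$ also have a common cover. The map it induces sends $\sigma$ to $\sigma'$, so it is the isometry just obtained. By Lemma \ref{coveriso} the two degrees agree, which gives (3).

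It remains to prove (1)$\Rightarrow$(2). Choose markings that put $X$ and $X'$ in the same component $\mathfrak M$, and let $\omega,\omega'$ be the classes of $\sigma,\sigma'$. By Proposition \ref{move}, it suffices to join $\omega$ and $\omega'$ by at most $3b_2$ moves. Moves are reversible, and by the previous paragraph they preserve condition (1).

\smallskip
\emph{Step 1: we find isotropic vectors $e\perp\omega$ and $e'\perp\omega'$ in $\Lambda_\Q$ with $(e,e')=1$.} The space ${\rm NS}(X)_\Q$ is nondegenerate and isotropic, so it contains isotropic vectors $e_0,f_0$ with $(e_0,f_0)=1$. By (1) and Witt's theorem, ${\rm NS}(X')_\Q$ is isometric to ${\rm NS}(X)_\Q$, so it contains such a pair $e_0',f_0'$ as well.

If one of $e_0,f_0$ has nonzero product with one of $e_0',f_0'$, we rescale these two vectors. Otherwise, replace $\omega$ by $\omega-(\omega,e_0')e_0$. The new period is orthogonal to the isotropic vectors $e_0$ and $f_0+e_0'$, whose product is $1$. So it is projective, and the replacement is a move along $e_0$. We can now take $e=f_0+e_0'$ and $e'=f_0'$.

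\smallskip
\emph{Step 2: we bring both periods into $W_\C$, where $W=\langle e,e'\rangle^\perp$.} Replace $\omega$ by $\omega-(\omega,e')e$, and $\omega'$ by $\omega'-(\omega',e)e'$. The new periods lie in $W_\C$, hence are projective. These replacements are therefore moves along $e$ and $e'$.

\smallskip
\emph{Step 3: we apply reflections.} The transcendental spaces of $\omega$ and $\omega'$ are now subspaces of $W$, and there is an isometry between them sending $\omega$ to $\omega'$. By Witt's theorem it extends to an isometry of $W$. By the Cartan--Dieudonn\'e theorem, this extension is a product of at most $b_2-2$ reflections in vectors of $W$. Lemma \ref{refl} realizes each reflection by three moves.

In total we have used at most $1+2+3(b_2-2)$ moves.
\end{proof}

The cover we have constructed also identifies the rational equivalence classes of points on the two sides.

\begin{coro}
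In Theorem \ref{main}, one can choose $Z$ so that there is an isomorphism $\Phi:{\rm CH}_0(X)_\Q\to{\rm CH}_0(X')_\Q$ with $\Phi[p(z)]=[q(z)]$ for all $z\in Z$.
\end{coro}

\begin{proof}
The property is preserved when common covers are composed, so it suffices to treat one twist. The map $\mu$ of Lemma \ref{mu} induces maps $\mu_*$ and $\mu^*$ between ${\rm CH}_0(X)_\Q$ and ${\rm CH}_0(\overline A)_\Q$, with $\mu_*\mu^*=d^{2n}$.

Translation by a torsion point acts trivially on the rational Chow groups of an abelian variety \cite{Be2}. For $x\in X_b$ with $b\in U$, we therefore have
$$\mu^*\mu_*[x]=\sum_{a\in A_b[d]}[x+a]=d^{2n}[x].$$
The points of a dense Zariski open set generate ${\rm CH}_0$, so $\mu_*$ is an isomorphism. Put $\Phi=(\mu'_*)^{-1}\mu_*$. For the cover of Lemma \ref{twistcover}, the equality $\mu p=\mu'q$ gives $\Phi p_*=q_*$.
\end{proof}

\section{Descent to $K3$ surfaces}\label{sec3}

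We will obtain a correspondence between two powers of surfaces, and cut it down by curves in all factors but one on each side. The following lemma tells us how to choose the curves.

\begin{lemm}\label{lin}
Let $V=V_1\oplus\dots\oplus V_g$ be an orthogonal sum of symplectic planes, and let $I\subset V$ be an isotropic subspace. Then there are a set $K\subset\{1,\dots,g\}$ and vectors $v_k\in V_k$, for $k\in K$, such that the linear forms $\langle v_k,\cdot\,\rangle$ restrict to a basis of $I^*$.
\end{lemm}

\begin{proof}
Choose a family $(v_k)_{k\in K}$ whose forms are linearly independent on $I$, with $K$ maximal. Let $u\in I$ be killed by all these forms. We must show that $u=0$.

For $j\notin K$, maximality implies that every form $\langle v,\cdot\,\rangle$ with $v\in V_j$ is a combination of the chosen ones on $I$. Hence $u$ has zero component in $V_j$. For $k\in K$, the component of $u$ in the plane $V_k$ is orthogonal to $v_k$, hence proportional to $v_k$.

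Thus $u=\sum_{k\in K}c_kv_k$. Since $I$ is isotropic, $\sum c_k\langle v_k,\cdot\,\rangle$ vanishes on $I$. By independence, all the $c_k$ are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{k3}]
Lemma \ref{coveriso} gives (3)$\Rightarrow$(1). Assume (1), and choose an ample class $H$ on $S$, with $H^2=2g-2$. By \cite{Be1}, there is an orthogonal decomposition of Hodge structures
$$H^2(S^{[g]},\Z)=H^2(S,\Z)\oplus\Z\delta,\qquad(\delta,\delta)=2-2g.$$
Under it, $\sigma$ corresponds to the form induced by $\sum_ipr_i^*\sigma$. The same holds for $S'$. The divisor class $H-\delta$ is isotropic, so Theorem \ref{main} applies to $S^{[g]}$ and $S'^{[g]}$.

Pulling back the resulting common cover to the ordered products, we get an irreducible subvariety $R\subset S^g\times S'^g$ of dimension $2g$. It dominates both $S^g$ and $S'^g$, and on its smooth locus
\begin{equation}\label{sum}
\sum_ipr_i^*\sigma=\sum_kpr_k'^*\sigma'.
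\end{equation}
Let $z=(x_1,\dots,x_g;x_1',\dots,x_g')$ be a general point of $R$. Both projections are \'etale at $z$. The symplectic space $V=T_zR$ therefore has two orthogonal decompositions,
$$V=\bigoplus_iT_{x_i}S=\bigoplus_kT_{x_k'}S'.$$

For each $i\geq2$, choose an algebraic curve $C_i\subset S$ which passes through $x_i$ and is smooth there. The subspace $I=\bigoplus_{i\geq2}T_{x_i}C_i$ of $V$ is isotropic of dimension $g-1$. Apply Lemma \ref{lin} to $I$ and the second decomposition. We get an index $j$, and lines in the planes $T_{x'_k}S'$ for $k\neq j$, whose sum $I'$ is perfectly paired with $I$. Choose algebraic curves $C_k'\subset S'$, smooth at $x_k'$ and tangent to these lines.

In a neighborhood of $z$ in $R$, consider
$$P=\bigcap_{i\geq2}pr_i^{-1}(C_i),\qquad P'=\bigcap_{k\neq j}pr_k'^{-1}(C_k').$$
These subvarieties are smooth at $z$, of dimension $g+1$, with tangent spaces $I^\perp$ and $I'^\perp$. The perfect pairing gives
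$$I\cap I'^\perp=0,\qquad I'\cap I^\perp=0.$$
In particular $I\cap I'=0$, so $P$ and $P'$ meet transversally at $z$ along an algebraic surface $\Sigma$.

The differential of $pr_1:\Sigma\to S$ at $z$ has kernel $I\cap I'^\perp$, and that of $pr_j':\Sigma\to S'$ has kernel $I'\cap I^\perp$. Both maps are therefore dominant. All the other projections send $\Sigma$ into curves, so (\ref{sum}) restricts on $\Sigma$ to $pr_1^*\sigma=pr_j'^*\sigma'$.

A desingularization of the closure of $\Sigma$ is thus a common cover of $(S,\sigma)$ and $(S',\sigma')$. The map it induces on $T(S)$ sends $\sigma$ to $\sigma'$, so it is the given isometry. By Lemma \ref{coveriso}, the two degrees are equal.
\end{proof}

\section{The case of cubic fourfolds}\label{sec4}

Let $\UU$ be the integral hyperbolic plane and let $L$ be the abstract lattice underlying $L(Y)$. The lattice $L$ is even, of signature $(2,20)$ and discriminant $3$, and the OG10 lattice is $\Lambda=\UU\oplus L$. We use the following results.

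\smallskip
(C1) For every smooth cubic $Y$, the twisted intermediate Jacobian fibration has a projective compactification $\Jb^T(Y)$ of OG10 type, Lagrangian fibered over $\PP^5$ \cite{VoTw}, \cite{Sa}, \cite{LPZ}. Its transcendental space is Hodge isometric to $T(Y)$ \cite{LPZ}, \cite{GGO}.

\smallskip
(C2) For very general $Y$, there is a Hodge isometry $H^2(\Jb(Y),\Z)\cong\UU\oplus L(Y)$ \cite[Corollary 4.7]{DMS}. The class of the fibration spans the only isotropic ray in the closure of the movable cone \cite{Sa}.

\smallskip
(C3) Two manifolds of OG10 type with Hodge isometric second integral cohomology are birational \cite{On}. The primitive MBM classes in this deformation type have square $-2$, $-4$, $-6$ or $-24$ \cite{MO}.

\smallskip
(C4) A period in $L_\C$ which is orthogonal to no nonzero vector of $L$ comes from a smooth cubic fourfold \cite{La}, \cite{Lo}.

\begin{prop}\label{untwist}
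Let $\pi:M\to\PP^5$ be a Lagrangian fibration on a projective manifold of OG10 type, and let $e$ be a primitive class proportional to $c_1(\pi^*\mathcal O(1))$.

(1) The lattice $e^\perp/e$ is isomorphic to $L$. The Albanese fibration of $\pi$ is birational over $\PP^5$ to a Lagrangian fibration on a projective manifold $J$ of OG10 type, with a Hodge isometry $H^2(J,\Z)\cong\UU\oplus e^\perp/e$.

(2) If $e^\perp/e$ is Hodge isometric to $L(Y)$ with $Y$ very general, then the Albanese fibration of $\pi$ is, over a dense open set, the intermediate Jacobian fibration of $Y$.
\end{prop}

\begin{proof}
Write $(e,\Lambda)=k\Z$. Then $\Lambda+\Z e/k$ is an integral overlattice of index $k$, so $k^2$ divides $3$ and $k=1$. As $\Lambda$ is even, there is an isotropic $f\in\Lambda$ with $(e,f)=1$. The lattice $\langle e,f\rangle^\perp\cong e^\perp/e$ has the signature and discriminant form of $L$. It is isomorphic to $L$, which is unique in its genus.

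Let $J$ be the deformation given by (P5) whose period is $\sigma-(\sigma,f)e$. Its second cohomology is $\UU\oplus e^\perp/e$ as a Hodge lattice, so $J$ is projective. By the proof of Proposition \ref{move}, it has the same Albanese fibration as $M$. To prove (1), it remains to find a rational section of $\pi:J\to\PP^5$.

Let $(J_s)_{s\in\Delta}$ be the $20$-dimensional family of small deformations of $J$ on which $e$ and $f$ remain of type $(1,1)$. By \cite{Mat2}, $\pi$ extends to Lagrangian fibrations $\pi_s:J_s\to\PP^5$. Let $H$ be the pull-back of the hyperplane class.

For very general $s$, results (C4), (C2) and (C3) show that $J_s$ is birational to $\Jb(Y_s)$ for a very general cubic $Y_s$. A birational map between hyper-K\"ahler manifolds is an isomorphism in codimension $1$, and it preserves the quadratic form and the movable cone. By (C2), it therefore identifies the two fibrations. So $\pi_s$ has a rational section, whose closure is an effective $5$-cycle $D_s$ with $H^5\cdot D_s=1$.

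The relative space of effective $5$-cycles has countably many irreducible components. After shrinking $\Delta$, the $J_s$ carry a smooth family of K\"ahler forms. The volume of a cycle depends only on its class and on $s$, so by Bishop's compactness theorem each component is proper over $\Delta$. By Baire's theorem, some component consisting of cycles of $H^5$-degree $1$ surjects onto $\Delta$.

We obtain an effective cycle $D$ on $J$ with $H^5\cdot D=1$. One of its components maps birationally onto $\PP^5$, which proves (1).

In the situation of (2), the argument used for $J_s$ applies to $J$ itself. It shows that $J$ is birational to $\Jb(Y)$ compatibly with the fibrations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
(1) By (C1), Theorem \ref{main} applies to $\Jb^T(Y)$ and $\Jb^T(Y')$, with $b_2=24$. A diagram as in the statement is a chain of twists, so it gives a Hodge isometry by Lemmas \ref{twistcover} and \ref{coveriso}.

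Conversely, a Hodge isometry gives a chain of twists $M_0,\dots,M_k$ with $k\leq72$. Let $J_i$ be the model, provided by Proposition \ref{untwist}, of the Albanese fibration common to $M_{i-1}$ and $M_i$. The dominant rational maps are those of Lemma \ref{mu}.

\smallskip
(2) Write $\Lambda=\Z e\oplus\Z f\oplus L(Y)$, where $e$ and $f$ are isotropic with $(e,f)=1$. Let $\omega\in L(Y)_\C$ be the period of $Y$, and put
$$\omega_1=\omega-\frac{(\omega,w)}r\,e,\qquad g=rf+w-\frac{(w,w)}{2r}\,e.$$
Let $M$ be a manifold of OG10 type with period $\omega_1$.

Since $L(Y)$ has no nonzero Hodge class, an integral vector $ae+bf+y$ is orthogonal to $\omega_1$ exactly when $y=bw/r$. This forces $r\mid b$. Thus
$${\rm NS}(M)=\Z e\oplus\Z g,\qquad(e,e)=(g,g)=0,\qquad(e,g)=r.$$
So $M$ is projective. All squares in ${\rm NS}(M)$ are divisible by the prime $r\geq5$, so by (C3) there is no MBM class of type $(1,1)$. By (P3), both $e$ and $g$ are nef up to sign. By (P4), they define two Lagrangian fibrations on $M$.

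The Hodge lattice $e^\perp/e$ is $L(Y)$. To compute $g^\perp/g$, note that $x=ae+bf+y$ is orthogonal to $g$ if and only if
$$a=-\frac{(y,w)}r+\frac{b\,(w,w)}{2r^2}.$$
For integral $b$ and $y$, this number is an integer exactly when $r$ divides $(y,w)$. Consider the map $x\mapsto y-bw/r$ on $g^\perp$. It preserves the quadratic form, has kernel $\Z g$ and image $L'$, and sends $\omega_1$ to $\omega$. Hence $g^\perp/g\cong L'$ as Hodge lattices.

By Proposition \ref{untwist}(1), $L'$ is isomorphic to $L$ as a lattice. It has no nonzero Hodge class, so by (C4) it is $L(Y')$ for a smooth cubic $Y'$. Passing to a neighbor defines countably many finite algebraic correspondences on the period space, so $Y'$ is very general when $Y$ is. Proposition \ref{untwist}(2) now identifies the two Albanese fibrations of $M$ with the intermediate Jacobian fibrations of $Y$ and $Y'$.
\end{proof}

\end{document}
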